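\documentclass[leqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\CH}{{\rm CH}}
\newcommand{\End}{{\rm End}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Higher coniveau notches of the Dwork family and its mirror}
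\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The motives of a smooth member $X_\lambda$ of the Dwork family and of its mirror $Y_\lambda$ are known to agree modulo coniveau one. We prove that every Schur functor of their common part is divisible by the power of the Lefschetz motive that Hodge theory predicts. This gives Voisin's conjecture on zero cycles for every $X_\lambda$ and $Y_\lambda$. For very general complex $\lambda$ it gives the generalized Hodge and Bloch conjectures for all powers of $Y_\lambda$, for all powers of the Dwork quintic, and in coniveau one for all powers of $X_\lambda$.
\end{abstract}

\maketitle

\section*{Introduction}

Fix $n\geq 2$, put $\nu=n+1$ and $d=n-1$, and let $k$ be a perfect field in which $\nu$ is invertible. For $\lambda\in k$ the Dwork hypersurface $X_\lambda\subset\PP^n$ is given by
$$
X_0^{\nu}+\dots+X_n^{\nu}+\lambda X_0\cdots X_n=0 .
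$$
We always assume that it is smooth; it is then a Calabi--Yau variety of dimension $d$. The group $G=\{(\zeta_i)\in\mu_\nu^{\nu}:\prod\zeta_i=1\}/\mu_\nu$ acts by scaling the coordinates. By the mirror $Y_\lambda$ we mean the inverse image of $X_\lambda/G$ in a smooth projective toric resolution of $\PP^n/G$. This includes the crepant resolutions coming from Batyrev's construction \cite{B}.

We use Chow motives with rational coefficients, and $\Q(-1)$ is the Lefschetz motive. Let $P$ be the average of the graphs of the elements of $G$. Chatzistamatiou proved in \cite[Theorem~2.3]{Ch} that each of $X_\lambda$ and $Y_\lambda$ is the sum of $(X_\lambda,P)$ and a motive of the form $N\otimes\Q(-1)$, with $N$ effective. This explains Wan's congruence between their numbers of points \cite{W}. His theorem concerns the first notch of the coniveau filtration, and it leaves open the structure of the common part $(X_\lambda,P)$.

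In this paper we treat the higher notches, for the common part and all its tensor powers. Removing the powers of the hyperplane class from $(X_\lambda,P)$ leaves a motive $M$ of rank $n$. For a partition $\mu=(\mu_1\geq\mu_2\geq\cdots)$ let $S_\mu M$ be the Schur functor, with signs chosen so that its cohomology is $S_\mu$ of the vector space $H^d(M)$.

\begin{thmA}
Let $X_\lambda$ be any smooth member of the Dwork family over $k$.
\begin{enumerate}
\item[(i)] There are an effective motive $N$ and integers $b_i\geq 0$ with
$$
X_\lambda\cong M\oplus\bigoplus_{i=0}^{d}\Q(-i)\oplus N\otimes\Q(-1),\qquad
Y_\lambda\cong M\oplus\bigoplus_{i=0}^{d}\Q(-i)^{\oplus b_i}.
$$
\item[(ii)] For every partition $\mu$ there is an effective motive $N_\mu$ with
$$
S_\mu M\cong N_\mu\otimes\Q(-c(\mu)),\qquad c(\mu)=\sum_i (i-1)\mu_i .
$$
If $\mu$ has more than $n$ parts then $N_\mu=0$. If it has at most $n$ parts and ${\rm char}(k)=0$, then $c(\mu)$ cannot be replaced by a larger integer.
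\end{enumerate}
\end{thmA}

The first isomorphism in (i) is the one from \cite{Ch}, and we take it as an input. The main point is (ii). The case $\mu=(1,1)$ yields
$$
a\times a'=(-1)^{d}\,a'\times a
$$
for all zero cycles $a,a'$ of degree zero on $X_\lambda$ or on $Y_\lambda$ (Corollary \ref{consequences}). Voisin conjectured this identity for all Calabi--Yau varieties \cite{V1}, \cite[Conjecture~4.37]{V3}. Bini, Laterveer and Pacienza proved it for the Fermat quintic and the Fermat sextic, that is, for $\lambda=0$ and $n=4,5$ \cite{BLP}.

For very general $\lambda$, Theorem A accounts for all the coniveau that Hodge theory predicts on the powers of the mirror. We say that a Hodge structure has \emph{Hodge coniveau $\geq c$} if $h^{p,q}=0$ for $p<c$, and we write $N^*$ for the coniveau filtration.

\begin{thmB}
Let $k=\C$. The following holds for all $\lambda$ outside a countable set and all $m,c\geq 1$. Let $W=Y_\lambda^m$ or $W=X_\lambda^m$; in the second case assume that $c=1$ or $n\leq 4$.
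\begin{enumerate}
\item[(i)] Every Hodge substructure of $H^*(W,\Q)$ of Hodge coniveau $\geq c$ is contained in $N^cH^*(W,\Q)$.
\item[(ii)] Every direct summand $Q$ of the motive of $W$ whose cohomology has Hodge coniveau $\geq c$ is of the form $N\otimes\Q(-c)$ with $N$ effective. In particular $\CH_i(Q)=0$ for $i<c$.
\end{enumerate}
\end{thmB}

These are the generalized Hodge conjecture and the generalized Bloch conjecture. For such $\lambda$, the theorem of \cite{Ch} is statement (ii) for $m=c=1$ and the complements of $(X_\lambda,P)$. We do not determine the higher notches of $X_\lambda$ itself when $n\geq5$; see Remark \ref{open}.

The interest of both theorems lies in the range $n\geq4$. For $n\leq 3$ and $k=\C$ one has elliptic curves and K3 surfaces of Picard number at least $19$, whose motives come from abelian varieties \cite{P}. The same is true of the Fermat hypersurfaces in \cite{BLP}. For $n\geq4$ and very general $\lambda$ no such reduction is possible, since the Lie algebra of the Hodge group of $M$ then has a nonzero $(2,-2)$ part (Lemma \ref{hodgegroup}).

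The proof of Theorem A(ii) goes as follows. A finite cover of $X_\lambda/G$ is, on a dense open set, an abelian cover of a space of periodic difference operators of order one. The factorizations of a product of $m$ such operators correspond to flags that are stable under its monodromy, and changing the flag gives a birational action of $S_m$. We let the $m$ values of $\lambda$ vary independently and show that, on the motive, this action agrees with permutation of the factors. Then we let the values coincide. The alternating sum of the graphs specializes to a cycle supported where the monodromy is scalar, and this locus has codimension $\binom m2$.

Several ingredients come from elsewhere. Computing with cycles on the total space of a family is Voisin's method \cite{V2}. Refactorization is a form of the birational $R$-matrix (see \cite{ILP}), and specializing the graphs is a standard construction of the Springer action \cite[\S3.4]{CG}. The argument was suggested by the description of Kloosterman and hypergeometric sheaves through Hecke modifications \cite{HNY}, \cite{KY}, although no result of those papers is used. The cover in \ref{cover} is a geometric form of the Gauss multiplication formula; compare \cite{OY}.

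\section{Supports and the higher notches of the coniveau}

\subsection{Notation}\label{notation}
We follow the conventions of \cite[\S1.1]{Ch}, and write $V$ also for the motive of a smooth projective variety $V$. A motive $Q$ has \emph{coniveau $\geq c$} if $Q\cong N\otimes\Q(-c)$ with $N$ effective. By \cite[Proposition~1.2]{Ch}, an effective motive $Q$ over a perfect field has coniveau $\geq c$ if and only if
\begin{equation}\label{criterion}
\CH_i(Q_L)=0\quad\text{for all $i<c$ and all field extensions $L/k$.}
\end{equation}
In particular this property passes to direct summands.

Let $I^c(V)\subset\End(V)=\CH^{\dim V}(V\times V)$ consist of the classes supported on $D\times V$ for some closed subset $D\subset V$ of codimension $\geq c$.

\begin{lemma}\label{ideal}
\begin{enumerate}
\item[(i)] $I^c(V)$ is a two-sided ideal.
\item[(ii)] If $e\in I^c(V)$ is a projector with $e^t=e$, then $(V,e)$ has coniveau $\geq c$.
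\item[(iii)] Membership in $I^c$ is unchanged by extension of the base field, and it is preserved by specialization in a smooth projective family over a discrete valuation ring.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Composing on the side of the second factor does not change $D$. To compose with $\alpha$ on the other side, move $\alpha$ so that it meets $V\times D$ properly. The first projection $D'$ of the intersection has dimension $\leq\dim D$, and the composite is supported on $D'\times V$.

(ii) A cycle of dimension $<c$ on $V_L$ can be moved off $D_L$, so it is killed by $e$. Now use \eqref{criterion}.

(iii) A subset $D$ and a rational equivalence over an extension of $k$ are defined over a finitely generated $k$-algebra. Restrict them to a general closed point and push forward to $k$. For the second claim, the closure of $D$ is flat over the valuation ring, so its special fibre has codimension $\geq c$; then apply \cite[\S20.3]{F}.
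\end{proof}

\subsection{The motive $M$}\label{defM}
Write $X=X_\lambda$ and let $h$ be the hyperplane class. Set
$$
p=P-\frac1\nu\sum_{i=0}^d h^i\times h^{d-i},\qquad M=(X,p),\qquad M'=(X,{\rm id}-P).
$$
Then $p$ is a projector which equals its transpose and kills every $h^i$, and $(X,P)=M\oplus\bigoplus_{i=0}^d\Q(-i)$. By \cite[Theorem~2.3]{Ch}, the motive $M'$ has coniveau $\geq1$.

We let $w\in S_m$ act on $M^{\otimes m}$ by $\sgn(w)^d$ times the permutation of the factors, and use this action to define $S_\mu M$. In particular
\begin{equation}\label{em}
\Lambda^mM=(X^m,e_m),\qquad e_m=\frac1{m!}\sum_{w\in S_m}\sgn(w)^{d+1}\,\Gamma(w)\circ p^{\otimes m},
\end{equation}
where $\Gamma(w)$ is the graph of $w$. Note that $e_m^t=e_m$.

For $k=\C$ we have
\begin{equation}\label{hodgenumbers}
h^{i,d-i}(M)=1\qquad(0\leq i\leq d).
\end{equation}
Indeed, these numbers do not depend on $\lambda$. For $\lambda=0$ the invariant part of Griffiths' Jacobian ring has the basis $(X_0\cdots X_n)^i$, $0\leq i\leq d$.

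\begin{proposition}\label{mirror}
The motive of $Y_\lambda$ is the sum of $(X_\lambda,P)$ and finitely many motives $\Q(-i)$.
\end{proposition}
\begin{proof}
With $y_i=X_i^\nu$ and $s=X_0\cdots X_n$ we have $\PP^n/G=\{\prod y_i=s^\nu\}$, and $X/G$ is the hyperplane section $\sum y_i+\lambda s=0$. Its intersection $Y^\circ$ with the open orbit is smooth, since $G$ acts freely over that orbit. Any other orbit has homogeneous coordinates $(y_i)_{i\in I}$, and meets $X/G$ in $\{\sum_{i\in I}y_i=0\}$. An orbit of the toric resolution is the product of its image with a split torus. Hence $Y=Y_\lambda$ meets all orbits transversally and is smooth. Moreover $E=Y\setminus Y^\circ$ is stratified by open subsets of affine spaces over $k$.

Let $q:X\to X/G$ and $f:Y\to X/G$ be the projections, and let $S\subset X\times Y$ be the closure of the graph of $X\dashrightarrow Y$. The composite of $S$ and $S^t$ on $X\times X$ is supported on $X\times_{X/G}X$, which has dimension $d$. So it can be computed at the generic points, and it equals $|G|P$. Therefore $Y\cong(X,P)\oplus R$, where $\CH_*(R_L)$ is the kernel of $S^t_*:\CH_*(Y_L)\to\CH_*(X_L)$ for every extension $L/k$.

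The projection formula gives $q_*S^t_*=|G|f_*$. Thus an element of the kernel restricts to zero on $Y_L^\circ$, and comes from $\CH_*(E_L)$. The latter group is spanned by the closures of the strata. It follows that $\CH_*(R)\to\CH_*(R_L)$ is surjective for all $L$. A motive with this property is a sum of motives $\Q(-i)$ by \cite[Theorem~4.1]{T}.
\end{proof}

Together with \ref{defM} this proves Theorem A(i).

\section{Periodic difference operators}

In this section the base field is $\C$.

\subsection{}\label{operators}
Let $\sigma$ act on functions $f:\Z\to\C$ by $(\sigma f)(i)=f(i-1)$. Denote by $\cP_m$ the set of operators
$$
B=b_0+b_1\sigma+\dots+b_m\sigma^m
$$
such that the functions $b_j$ are $n$-periodic, $b_0$ and $b_m$ vanish nowhere, and $\sum_jb_j=1$. It is an open subset of an affine space of dimension $mn$. The last condition says that $B$ fixes the constant functions. So composition maps $\cP_j\times\cP_{j'}$ to $\cP_{j+j'}$, and the coefficient $b_0$ is multiplicative.

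The kernel of $B\in\cP_m$ has dimension $m$. It carries the \emph{monodromy} $g_B=\sigma^{-n}$. The elements of $\cA:=\cP_1$ are the operators $a+(1-a)\sigma$ with $a=(a_1,\dots,a_n)$ and $a_i\neq0,1$. Their monodromy is the scalar
\begin{equation}\label{za}
z(a)=\prod_{i=1}^n(1-a_i^{-1}).
\end{equation}

Fix $m\geq2$ and put $T=(\C^\times)^m$. Let $\tilde\cP$ be the variety of pairs $(B,F)$, where $B\in\cP_m$ and $F$ is a complete flag in $\ker B$ that is stable under $g_B$. The eigenvalues on the quotients $F_j/F_{j-1}$ define a morphism $\tilde\cP\to T$. We regard
$$
\cS=\tilde\cP\times_{\cP_m}\tilde\cP=\{(B,F,F')\}
$$
as a scheme over $T$ by means of the first flag.

A subscript $z\in T$ denotes the fibre of a scheme over $T$, or the refined Gysin pullback of a cycle class to that fibre. This pullback commutes with proper pushforward and flat pullback \cite[Theorem~6.2]{F}. Fix $z_0\in\C^\times$, put $o=(z_0,\dots,z_0)\in T$, and let $D\subset\tilde\cP_o$ be the locus where $g_B$ is scalar.

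\begin{lemma}\label{dimensions}
\begin{enumerate}
\item[(i)] The variety $\tilde\cP$ is smooth and irreducible of dimension $mn$. The formulas $B=A_m\cdots A_1$ and $F_j=\ker(A_j\cdots A_1)$ define an open immersion $\cA^m\to\tilde\cP$ over $T$.
\item[(ii)] $\dim\cS_o\leq md$.
\item[(iii)] $\dim D\leq md-\binom m2$, and $D$ is empty if $m>n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cP^\square\to\cP_m$ be the $\GL_m$-torsor of bases $f_1,\dots,f_m$ of $\ker B$. A basis gives row vectors $\ell(i)=(f_1(i),\dots,f_m(i))$ and a matrix $g\in\GL_m$ with $\ell(i+n)=\ell(i)g$. Any $m$ consecutive vectors $\ell(i)$ are independent. Hence $\sum_jb_j(i)\ell(i-j)=0$ is the unique relation among $\ell(i-m),\dots,\ell(i)$ whose coefficients have sum $1$. In particular $B$ is determined by its kernel.

Conversely, start with $g$ and $\ell(1),\dots,\ell(n)$, and define all $\ell(i)$ by $\ell(i+n)=\ell(i)g$. Suppose that any $m$ consecutive vectors are independent, and that the relation among any $m+1$ consecutive ones has nonzero sum of coefficients. By periodicity these are finitely many open conditions. The normalized relations then define an element of $\cP_m$. Thus $\cP^\square$ is an open subset of $\GL_m\times\C^{mn}$.

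(i) The pairs consisting of $g\in\GL_m$ and a $g$-stable flag form a smooth irreducible variety of dimension $m^2$. This gives the first claim. The operator $A_{j-1}\cdots A_1$ is surjective on functions and commutes with $\sigma^n$. So it identifies $F_j/F_{j-1}$ with $\ker A_j$, and our map is a map over $T$. The space $F_j$ determines $A_j\cdots A_1$, so the flag determines every $A_j$. An injective morphism between smooth irreducible complex varieties of equal dimension is an open immersion.

(ii) The pairs of flags in a relative position of length $l$ form a variety of dimension $\binom m2+l$. The unipotent matrices preserving such a pair form a variety of dimension $\binom m2-l$. Hence $\dim\cS_o\leq m(m-1)+mn-m^2=md$.

(iii) In the same way $\dim D\leq\binom m2+mn-m^2=md-\binom m2$. If $g$ is scalar then all $\ell(i)$ lie in the span of $\ell(1),\dots,\ell(n)$, which forces $m\leq n$.
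\end{proof}

\subsection{}
Let $S_m$ act on $T$ by permuting the coordinates. If $(B,F)$ lies over a point $z$ with distinct coordinates and $w\in S_m$, there is a unique stable flag $F'$ such that $(B,F')$ lies over $wz$. This defines birational automorphisms $R_w$ of $\tilde\cP$, and hence of $\cA^m$, with $R_{ww'}=R_wR_{w'}$. Let $\Gamma_w\subset\cS$ be the closure of the graph of $R_w$, and put
$$
\Xi=\sum_{w\in S_m}\sgn(w)\,[\Gamma_w]_o\in\CH_{md}(\cS_o).
$$
By Lemma \ref{dimensions}(ii), the class $\Xi$ is a well-defined linear combination of irreducible components of $\cS_o$.

\begin{proposition}\label{springer}
The first projection maps the support of $\Xi$ into $D$.
\end{proposition}
\begin{proof}
Let $C$ be a component that occurs in $\Xi$, and let $1\leq j<m$. Let $\rho:\cS\to\rho(\cS)$ be the proper map which forgets the subspace $F'_j$. If $s$ is the transposition $(j,j+1)$, then $\rho$ maps $\Gamma_w$ and $\Gamma_{sw}$ birationally onto the same variety. Therefore $\rho_*\Xi=0$. This holds as an equality of cycles, because $\dim\rho(\cS_o)\leq md$.

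The fibre of $\rho$ through a point of $\cS_o$ is the set of lines in the plane $F'_{j+1}/F'_{j-1}$ which are stable under the nilpotent endomorphism $g_B-z_0$. On the open set where this endomorphism is nonzero, the fibre is a single point. If $C$ met this open set, then $\rho_*[C]$ would be nonzero and no other component would have the same image. This contradicts $\rho_*\Xi=0$. So the endomorphism vanishes along $C$, and $\rho^{-1}\rho(C)$ is a $\PP^1$-bundle over $\rho(C)$. It is irreducible and contains $C$, so it equals $C$.

Thus, for every $j$, the set $C$ is stable under arbitrary changes of $F'_j$. Any two flags are joined by a sequence of such changes. Hence at each point of $C$ the monodromy preserves all flags, and is scalar.
\end{proof}

\section{Application: exterior powers of the common motive}

Until the last step of the proof of Theorem \ref{main} we work over $\C$, and Chow groups have complex coefficients.

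\subsection{}\label{quotient}
Let $\bar\cY\subset\PP^n\times\C^\times$ be the family with fibres
$$
\bar Y_z=\Bigl\{\nu^\nu\prod_i y_i=z\Bigl(\sum_i y_i\Bigr)^{\nu}\Bigr\}.
$$
For $z\neq1$ choose $\lambda$ with $z=(-\nu/\lambda)^\nu$, and write $X(z)=X_\lambda$. This gives all smooth members with $\lambda\neq0$. The formula $y_i=X_i^\nu$ defines a finite surjection $q:X(z)\to\bar Y_z$ whose fibres are the $G$-orbits.

For $z\in T$ we use the symbols $X(z)$, $\bar Y_z$, $q$, $p$ for the products over the $m$ coordinates of $z$, and similarly for the objects introduced below. Whenever $X(z)$ occurs, all coordinates of $z$ are different from $1$.

By \cite[Example~1.7.6]{F}, the map $|G|^{-m}(q\times q)_*$ identifies the $G^{2m}$-invariant classes on $X(z)\times X(z')$ with the classes on $\bar Y_z\times\bar Y_{z'}$. We use this identification without further notice. It takes $P^{\otimes m}$ to the diagonal, and it respects the action of correspondences on forms of top degree.

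\begin{lemma}\label{spread}
Let $\Theta$ be a cycle of dimension $mn$ on $\bar\cY^m\times_T\bar\cY^m$. There is a constant $\kappa$ such that $p\circ\Theta_z\circ p=\kappa p$ in $\End(X(z))$ for all $z$.
\end{lemma}
\begin{proof}
Let $L_i\cong\PP^{n-2}$ be the linear space $y_i=\sum_jy_j=0$. The complement of $\bigcup_iL_i\times\C^\times$ in $\bar\cY$ is
$$
\cY^\circ=\{y\in(\C^\times)^{n+1}:\textstyle\sum y_i=1\}.
$$
Let $\cW=\cY^\circ\times_{\C^\times}\cY^\circ$, and let $\Delta\cong\cY^\circ$ be the diagonal. With $u_i=y_i'/y_i$, the equations of $\cW$ are
$$
\prod u_i=1,\qquad\sum y_i=1,\qquad\sum u_iy_i=1.
$$
If all $u_i$ are equal, they are equal to $1$ and we are on $\Delta$. Otherwise the two linear equations in $y$ are independent. So $\cW\setminus\Delta$ is open in an affine bundle over an open subset of an affine space, and it has dimension $2n-1>n$.

Stratify $\cW^m$ by products of copies of $\Delta$ and $\cW\setminus\Delta$. The Chow groups of each stratum vanish below its dimension, and every stratum except $\Delta^m$ has dimension $>mn$. Hence $\CH_{mn}(\cW^m)$ is spanned by $[\Delta^m]$.

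It follows that $\Theta$ is equivalent to $\kappa$ times the relative diagonal plus cycles on which one of the $2m$ points lies in some $L_i$. Such a locus is the product of $L_i$ with a scheme over $T$. So these cycles, and their pullbacks to a fibre, are sums of exterior products in which one factor is a linear subspace of $L_i$. Since $L_i$ is the image of the hyperplane section $X_i=0$, such a subspace corresponds to a multiple of a power of $h$. It is therefore killed by $p$.
\end{proof}

\subsection{}\label{cover}
Let $\bar\cZ\subset(\PP^1)^n\times\C^\times$ be the family with fibres
$$
\bar Z_z=\Bigl\{\prod_{i=1}^n(v_i^\nu-t_i^\nu)=z\prod_{i=1}^nv_i^\nu\Bigr\},
$$
where $(v_i:t_i)$ are homogeneous coordinates. Index the coordinates of $\PP^n$ by $\zeta\in\mu_\nu$ and put $y_\zeta=\prod_i(v_i-\zeta t_i)$. A binary form of degree $n$ is determined by its values at $n+1$ points, so this is the quotient map $(\PP^1)^n\to\PP^n$ by $S_n$. We have
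$$
\prod_\zeta y_\zeta=\prod_i(v_i^\nu-t_i^\nu),\qquad\sum_\zeta y_\zeta=\nu\prod_iv_i .
$$
Thus $\bar\cZ$ is the inverse image of $\bar\cY$, and we obtain a finite map $\pi:\bar\cZ\to\bar\cY$.

The group $\mu_\nu^n$ acts on $\bar\cZ$ by scaling the $v_i$. Let $\cZ\subset\bar\cZ$ be the open set where all $v_it_i\neq0$; on it we put $t_i=1$. Its fibres $Z_z$ are dense in $\bar Z_z$. By \eqref{za}, the formula $a_i=v_i^\nu$ makes $\cZ$ an \'etale $\mu_\nu^n$-cover of $\cA$, compatibly with the maps to $\C^\times$. The boundary component $\{v_it_i=0\}$ is fixed pointwise by the $i$-th factor $\mu_\nu$.

Define a function on $\cZ$ and a $d$-form on $\cA_z$ by
$$
u=v_1v_2^2\cdots v_n^n,\qquad
\eta_z=\Bigl(\bigwedge_{i=1}^n d\log(1-a_i^{-1})\Bigr)\Big/d\log z .
$$
Let $\chi$ be the character by which $\mu_\nu^n$ acts on $u$. It is nontrivial on each factor. We call a rational form \emph{holomorphic} if it is regular on a smooth projective model.

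\begin{lemma}\label{forms}
The holomorphic $d$-forms on $Z_z$ with character $\chi$ are the multiples of $u\eta_z$. There is a form $\omega_z$ on $\bar Y_z$, with $q^*\omega_z$ holomorphic and nonzero, such that $u\eta_z$ is the $\chi$-component of $\pi^*\omega_z$, and $\pi_*(u\eta_z)=\omega_z$.
\end{lemma}
\begin{proof}
Consider the form $\bigl(\bigwedge_{i=1}^nd\log(y_i/y_0)\bigr)/d\log z$ on $\bar Y_z$. Its pullback to $X(z)$ is a nonzero multiple of the usual residue form, so it is holomorphic. The $y_\zeta$ are affine functions of the elementary symmetric polynomials in the $v_i$, and the Jacobian of these polynomials is the Vandermonde determinant. So the numerator pulls back to a nonzero constant times
$$
\det(v_i^{j-1})_{i,j}\,\frac{dv_1\wedge\dots\wedge dv_n}{\prod_i(v_i^\nu-1)}
=\nu^{-n}\det(v_i^{j})_{i,j}\,\bigwedge_id\log(1-v_i^{-\nu}),
$$
where $1\leq i,j\leq n$. After scaling we obtain a form $\omega_z$ with
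$$
\pi^*\omega_z=\det(v_i^j)\,\eta_z=\sum_{\tau\in S_n}\tau^*(u\eta_z).
$$
The summands have distinct characters. This proves the second assertion, and shows that $u\eta_z$ is holomorphic.

The hypersurface $\bar Z_z$ is reduced, so holomorphic $d$-forms are sections of its dualizing sheaf. Let $\Phi$ be its equation. By adjunction these sections are spanned by the residues of $\Phi^{-1}\prod v_i^{j_i}\bigwedge d\log v_i$ with $1\leq j_i\leq n$. These forms have distinct characters, so the $\chi$-eigenspace has dimension one.
\end{proof}

\begin{thm}\label{main}
Let $k$ be a perfect field in which $n+1$ is invertible, and let $X_\lambda$ be smooth. Then $\Lambda^mM$ has coniveau $\geq\binom m2$ for all $m$, and it is zero for $m>n$.
\end{thm}
\begin{proof}
We may assume $m\geq2$. Put $c=\binom m2$. By Lemma \ref{ideal}(ii) it is enough to show that the projector $e_m$ of \eqref{em} lies in $I^c(X_\lambda^m)$, and vanishes if $m>n$. In the first three steps $k=\C$, $\lambda\neq0$ and $z_0=(-\nu/\lambda)^\nu$, so that $X(o)=X_\lambda^m$.

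\smallskip
\emph{Step 1: transfer of the cycles $\Gamma_w$.}
Let $\cS'\subset\cZ^m\times\cZ^m$ be the inverse image of the open subset $\cA^m\times_{\cP_m}\cA^m$ of $\cS$. Write $u$ also for the product of the $m$ functions $u$ on $\cZ^m$. Since $b_0$ is multiplicative, $u^\nu=\prod_ib_0(i)^i$ is a function of $B=A_m\cdots A_1$. Hence
$$
\theta(v,v')=u(v)/u(v')
$$
is a locally constant function $\cS'\to\mu_\nu$. For a cycle $\gamma$ on $\cS$, let $\gamma'$ be its pullback to $\cS'$, with each component multiplied by the value of $\theta$ on it. This operation commutes with passage to a fibre. The cycle $\gamma'$ is an eigenvector for $\mu_\nu^{2mn}$, with a character $\psi$ which does not depend on $\gamma$ and is nontrivial on each factor.

Let $\bar\Gamma'_w$ be the closure of $\Gamma'_w$ in $\bar\cZ^m\times\bar\cZ^m$, and put $\Theta_w=(\pi\times\pi)_*\bar\Gamma'_w$. This cycle has dimension $mn$ and lies over the graph of $w:T\to T$. Apply $w^{-1}$ to the second factor $\bar\cY^m$ and use Lemma \ref{spread}. We find constants $\kappa_w$ such that
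\begin{equation}\label{kappa}
p\circ\Theta_{w,z}\circ p=\kappa_w\,\Gamma(w)\circ p\qquad\text{on }X(z)\times X(wz)
\end{equation}
for all $z$, including $z=o$.

\smallskip
\emph{Step 2: the fibre over $o$.}
Let $\bar\Xi'$ be the closure of $\Xi'$ in $\bar Z_o\times\bar Z_o$. The class
$$
\sum_w\sgn(w)\,\bar\Gamma'_{w,o}-\bar\Xi'
$$
vanishes on $Z_o\times Z_o$, so it is represented by a cycle on the boundary. Every irreducible subvariety of the boundary is fixed pointwise by one of the factors $\mu_\nu$, and is therefore killed by the projector onto the $\psi$-eigenspace. Our class lies in this eigenspace, so it is zero.

By Proposition \ref{springer} and Lemma \ref{dimensions}(iii), the first projection of the support of $\bar\Xi'$ has dimension $\leq md-c$, and is empty if $m>n$. Push forward by $\pi\times\pi$, and use \eqref{kappa} and Lemma \ref{ideal}(i). We obtain
\begin{equation}\label{relation}
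\sum_w\sgn(w)\,\kappa_w\,\Gamma(w)\circ p\ \in\ I^c(X_\lambda^m)\otimes\C,
\end{equation}
and this class is zero if $m>n$.

\smallskip
\emph{Step 3: the constants.}
Let $z\in T$ be general. Then $R_w$ induces a birational map $(\cA^m)_z\dashrightarrow(\cA^m)_{wz}$, and $\bar\Gamma'_{w,z}$ is the closure of the inverse image of its graph, weighted by $\theta$. This correspondence pulls back a top form $\phi$ on $Z_{wz}$ to $u\cdot R_w^*{\rm Tr}(\phi/u)$, where ${\rm Tr}$ is the trace for the cover $Z_{wz}\to(\cA^m)_{wz}$. By Lemma \ref{forms},
$$
(\bar\Gamma'_{w,z})^*\pi^*\omega_{wz}=\nu^{mn}\,u\,R_w^*\eta_{wz}.
$$
The left side is holomorphic, since pullbacks and traces of holomorphic forms are holomorphic. The right side has character $\chi$ in each of the $m$ factors. So Lemma \ref{forms} and the K\"unneth formula give a scalar $\epsilon_w(z)$ with
$$
R_w^*\eta_{wz}=\epsilon_w(z)\,\eta_z,\qquad
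\Theta_{w,z}^*\,\omega_{wz}=\nu^{mn}\epsilon_w(z)\,\omega_z .
$$
On the other hand $p$ fixes $\omega_z$, and $w^*\omega_{wz}=\sgn(w)^d\omega_z$. Comparison with \eqref{kappa} yields
$$
\kappa_w=\nu^{mn}\sgn(w)^d\epsilon_w(z).
$$
In particular $\epsilon_w=\epsilon_w(z)$ does not depend on $z$. Since $R_{ww'}=R_wR_{w'}$, the map $w\mapsto\epsilon_w$ is a character of $S_m$, hence trivial or equal to $\sgn$.

As $c\geq1$, the correspondence \eqref{relation} kills the holomorphic top form $\omega_o$. This says that $\sum_w\sgn(w)\epsilon_w=0$, so the character is trivial. Therefore \eqref{relation} equals $\nu^{mn}m!\,e_m$. Since $e_m$ has rational coefficients, the claim follows for $k=\C$ and $\lambda\neq0$.

\smallskip
\emph{Step 4: the general case.}
If ${\rm char}(k)=0$ and $\lambda\neq0$, embed $\Q(\lambda)$ in $\C$ and use Lemma \ref{ideal}(iii). In the remaining cases we may assume, by the same lemma, that $k$ is algebraically closed. Take the ring $k[[t]]$ in characteristic zero and the Witt ring $W(k)$ otherwise, and lift $\lambda$ to a nonzero element of it. The resulting family is smooth, and the claim holds for its generic fibre. The projector $e_m$ is built from graphs and hyperplane classes, so it is compatible with specialization, and Lemma \ref{ideal}(iii) applies again. The vanishing of $e_m$ for $m>n$ descends and specializes in the same way.
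\end{proof}

\subsection{Proof of Theorem A(ii)}
Let $m_1\geq m_2\geq\cdots$ be the lengths of the columns of $\mu$. By Pieri's rule $S_\mu M$ is a direct summand of $\bigotimes_j\Lambda^{m_j}M$. By Theorem \ref{main} this product has coniveau $\geq\sum_j\binom{m_j}2=c(\mu)$, and it vanishes if $m_1>n$.

For the last claim we may assume $k=\C$. By \eqref{hodgenumbers} there is a basis $x_0,\dots,x_d$ of $H^d(M,\C)$ with $x_i$ of type $(i,d-i)$. If $m_1\leq n$, the highest weight vector $\bigotimes_j(x_0\wedge\dots\wedge x_{m_j-1})$ of $S_\mu H^d(M,\C)$ has type $(c(\mu),*)$. So the coniveau is not larger than $c(\mu)$. \qed

\begin{corollary}\label{consequences}
Keep the assumptions of Theorem \ref{main}.
\begin{enumerate}
\item[(i)] If $a,a'$ are zero cycles of degree zero on $W=X_\lambda$ or $W=Y_\lambda$, then $a\times a'=(-1)^da'\times a$ in $\CH_0(W\times W)$.
\item[(ii)] The primitive motive $M\oplus M'$ of $X_\lambda$ satisfies $\CH_i(\Lambda^m(M\oplus M'))=0$ for $i\leq m-2$.
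\item[(iii)] If $k=\mathbb{F}_q$ and $\alpha_1,\dots,\alpha_n$ are the eigenvalues of Frobenius on $H^d(M)$, then $\alpha_{i_1}\cdots\alpha_{i_m}\in q^{\binom m2}\bar\Z$ for all $i_1<\dots<i_m$.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) By Theorem A(i), the zero cycles of degree zero on $W$ form the group $\CH_0(M)$. So $a\times a'-(-1)^da'\times a$ lies in $\CH_0(\Lambda^2M)=0$.

(ii) The summand $\Lambda^jM\otimes\Lambda^{m-j}M'$ has coniveau $\geq\binom j2+m-j\geq m-1$.

(iii) The eigenvalues of Frobenius on an effective motive are algebraic integers.
\end{proof}

For threefolds, (ii) is the stronger form of Voisin's conjecture discussed in \cite[\S6]{L}. Statement (iii) is the known bound of the Newton polygon by the Hodge polygon, and Theorem \ref{main} gives a motivic reason for it.

\section{The generalized Hodge and Bloch conjectures}

In this section $k=\C$. We allow Tate twists of either sign, and write $H(Q)$ for the rational cohomology of a motive $Q$. We use Kimura's theory of finite-dimensional motives \cite{Ki}. They include the motives of abelian varieties, and they are stable under sums, summands and tensor products. A homologically trivial endomorphism of such a motive is nilpotent. The motive $M$ is finite-dimensional because $\Lambda^{n+1}M=0$.

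\begin{lemma}\label{low}
If $n\leq3$ then $M'$ is a sum of motives $\Q(-i)$. If $n=4$ then $M'\cong A\otimes\Q(-1)$, where $A$ is a direct summand of $h^1$ of an abelian variety.
\end{lemma}
\begin{proof}
By \cite[Lemma~2.2 and the proof of Proposition~1.2]{Ch}, the projector $e={\rm id}-P$ is supported on $X\times E$ for a divisor $E$. Since $e=e^t$, it is also supported on $E\times X$. Let $S$ be a resolution of $E$. Then $e=e\circ e$ factors through a morphism $S\to S\otimes\Q(-1)$, that is, through a class $\delta\in\CH^{n-3}(S\times S)$.

For $n=2$ this class is zero. For $n=3$ it is a combination of components of $S\times S$, so it factors through a sum of Lefschetz motives. For $n=4$ it is a divisor class. On each component of $S\times S$ it is the sum of classes pulled back from the two factors and of a divisorial correspondence. So $\delta$ factors through a sum of motives $\Q(-i)$ and $h^1({\rm Alb}\,S)\otimes\Q(-1)$, and $M'$ is finite-dimensional. As $H(M')$ lies in degree $3$, the composite $M'\to h^1({\rm Alb}\,S)\otimes\Q(-1)\to M'$ is the identity on cohomology. It is therefore invertible.
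\end{proof}

We put $A=0$ if $n\neq4$, and $V=H(M)$. Let $\mathfrak g=\mathfrak{sp}(V_\C)$ if $n$ is even and $\mathfrak g=\mathfrak{so}(V_\C)$ if $n$ is odd.

\begin{lemma}\label{hodgegroup}
For $\lambda$ outside a countable set, the complex Lie algebra of the Hodge group of $V\oplus H(A)$ is $\mathfrak g\oplus\mathfrak{sl}_2^{\oplus s}$ for some $s\geq0$. Here $V_\C$ is the standard representation of $\mathfrak g$, and $H(A)_\C$ is a sum of standard representations of the factors $\mathfrak{sl}_2$.
\end{lemma}
\begin{proof}
Outside a countable set, the connected algebraic monodromy group is a normal subgroup of the derived Hodge group \cite[Theorem~1]{A}. In particular it is semisimple. Its image in $\GL(V_\C)$ has Lie algebra $\mathfrak g$ by \cite[\S8]{Ka}; see also \cite[Theorem~6.5]{BH}. The Hodge group preserves the polarization, so this settles the case $n\neq4$.

Let $n=4$, and let $H_\xi\subset H^3(X_\lambda,\C)$ be a nonzero eigenspace for a character $\xi\neq1$ of $G$. The Jacobian ring shows that $H_\xi^{2,1}$ and $H_\xi^{1,2}$ are lines. For small $\lambda$, and up to permutation of the variables, they are spanned by the monomials in one column of the following table:
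$$
\begin{array}{c|cccc}
H_\xi^{2,1}&X_0^2X_1^2X_2&X_0^2X_1X_2X_3&X_0^3X_1X_2&X_0^3X_1^2\\[2pt]
H_\xi^{1,2}&X_0^3X_1^3X_2^2X_3X_4&X_0^3X_1^2X_2^2X_3^2X_4&X_1^3X_2^3X_3^2X_4^2&X_0X_2^3X_3^3X_4^3
\end{array}
$$
Up to a nonzero factor, the derivative of the period map is multiplication by $X_0\cdots X_4$. By the relations $5X_i^4=-\lambda\prod_{j\neq i}X_j$, it sends the upper entry to a nonzero multiple of the lower one when $\lambda\neq0$. By the theorem of the fixed part, the monodromy on $H_\xi$ is infinite. The connected monodromy group is semisimple, so its image is ${\rm SL}(H_\xi)$.

The space $\bigoplus_\xi\Lambda^2H_\xi$ is defined over $\Q$ and has type $(3,3)$, so the Hodge group acts trivially on it. Thus our Lie algebra lies in $\mathfrak{sp}_4\oplus\bigoplus_\xi\mathfrak{sl}(H_\xi)$ and surjects onto each of these simple factors. Goursat's lemma gives the claim.
\end{proof}

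\subsection{}
From now on $\lambda$ is as in Lemma \ref{hodgegroup}. Let $\cC$ be the category of direct summands of finite sums of motives $M^{\otimes a}\otimes A^{\otimes b}\otimes\Q(j)$, with $j\in\Z$. Its objects are finite-dimensional. It contains $(X_\lambda,P)^{\otimes m}$. It also contains $Y_\lambda^m$ by Proposition \ref{mirror}, and $X_\lambda^m$ for $n\leq4$ by Lemma \ref{low}.

\begin{proposition}\label{category}
\begin{enumerate}
\item[(i)] For $Q,Q'\in\cC$, every morphism of Hodge structures $H(Q')\to H(Q)$ is induced by a morphism of motives.
\item[(ii)] Let $Q\in\cC$, and let $E\subset H(Q)$ have Hodge coniveau $\geq c$. Then $E$ is a quotient of $H(Q')$ for some $Q'\in\cC$ of coniveau $\geq c$.
\item[(iii)] If $Q\in\cC$ and $H(Q)$ has Hodge coniveau $\geq c$, then $Q$ has coniveau $\geq c$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) The motives $M$ and $A$ are self-dual up to a twist. So it is enough to show that the Hodge classes in $V^{\otimes a}\otimes H(A)^{\otimes b}$ are algebraic. By Lemma \ref{hodgegroup} and classical invariant theory \cite[Appendix~F]{FH}, their complex span is generated, up to permutation of the factors, by tensor products of
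\begin{itemize}
\item the invariant in $V^{\otimes2}$, which is the class of $p$;
\item invariants in $H(A)^{\otimes2}$, which are combinations of divisor classes;
\item for odd $n$, a generator of $\Lambda^nV$.
\end{itemize}
By Theorem \ref{main} we have $\Lambda^nM\cong N\otimes\Q(-\binom n2)$ with $N$ effective. The cohomology of $N$ lies in degree $nd-n(n-1)=0$, so the last class is algebraic too.

(ii) We may assume that $E$ is irreducible. Choose an irreducible representation $U\subset E_\C$ of the Hodge group. Let $x_i\in V^{i,d-i}$ be nonzero. We use the Borel subalgebra that stabilizes the flag $\langle x_0\rangle\subset\langle x_0,x_1\rangle\subset\cdots$ and the space $H^{0,1}(A)$. Since $U$ occurs in a tensor product of standard representations, it is isomorphic to the representation generated by a highest weight vector
$$
x=\bigotimes_j(x_0\wedge\dots\wedge x_{m_j-1})\otimes f_1\otimes\dots\otimes f_b\in H(Q_0)_\C,
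\qquad Q_0=\bigotimes_j\Lambda^{m_j}M\otimes A^{\otimes b},
$$
with $m_j\leq n/2$ and $f_i\in H^{0,1}(A)$. Put $c_0=\sum_j\binom{m_j}2$. The vector $x$ has type $(c_0,*)$, and $Q_0$ has coniveau $\geq c_0$ by Theorem \ref{main}.

By semisimplicity there is a map $H(Q_0)_\C\to E_\C$ which is equivariant for the Hodge group and does not kill $x$. It follows that the weights differ by an even integer $2r$, and that this map is a linear combination of morphisms of Hodge structures $H(Q_0)(-r)\to E$. One of them does not kill $x$. It is surjective, because $E$ is irreducible. It also shows that $E$ has a nonzero part of type $(c_0+r,*)$, so $c_0+r\geq c$. We take $Q'=Q_0\otimes\Q(-r)$.

(iii) By (ii), $H(Q)$ is a quotient, hence a direct summand, of $H(Q')$ with $Q'$ of coniveau $\geq c$. By (i) there are morphisms $Q\to Q'\to Q$ whose composite is the identity on cohomology. By nilpotence the composite is invertible, so $Q$ is a direct summand of $Q'$.
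\end{proof}

\subsection{Proof of Theorem B}
Morphisms of effective motives respect the coniveau filtration, by \cite[Theorem~1.1]{AK} and \cite[\S1.5]{Ch}. So if $Q'$ has coniveau $\geq c$, then every morphism $Q'\to W$ maps $H(Q')$ into $N^cH^*(W,\Q)$. If $W\in\cC$, both statements now follow from Proposition \ref{category}.

It remains to treat $W=X_\lambda^m$ with $c=1$. By Proposition \ref{category}(i), and since projectors lift modulo a nil ideal, we can write $(X_\lambda,P)^{\otimes m}=Q_0\oplus Q_1$, where $H(Q_1)$ is the largest Hodge substructure of Hodge coniveau $\geq1$. Then $Q_1$ has coniveau $\geq1$ by Proposition \ref{category}(iii). The same holds for $M'$, and so
$$
W=Q_0\oplus Q_2
$$
with $Q_2$ of coniveau $\geq1$. By construction $H(Q_0)$ has no nonzero Hodge substructure of Hodge coniveau $\geq1$. Hence any such substructure of $H(W)$ lies in $H(Q_2)\subset N^1$. This proves (i).

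For (ii), let $Q=(W,e)$ and let $e_0\in\End(Q_0)$ be the component of $e$. On cohomology $e_0$ factors through $H(Q)$, so it is homologically trivial and hence nilpotent. For every extension $L/\C$, the projector $e$ acts on $\CH_0(W_L)=\CH_0(Q_{0,L})$ as $e_0$. This action is both idempotent and nilpotent, so it is zero. We conclude by \eqref{criterion}. \qed

\begin{remark}\label{open}
One expects Theorem B to hold for $X_\lambda^m$ with all $c$ and $n$, and for every smooth member. We have not proved this. For $n\geq5$ some summands of $M'$ have Hodge coniveau $\geq2$, and for $M'$ we use only the bound of \cite{Ch}. For special $\lambda$ Theorem A remains valid, but the Hodge group can be smaller than in Lemma \ref{hodgegroup}, and our cycles need not account for the additional Hodge substructures.
\end{remark}

\begin{thebibliography}{HNY}

\bibitem[A]{A} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992), 1--24.

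\bibitem[AK]{AK} D.~Arapura, S.-J.~Kang, \emph{Functoriality of the coniveau filtration}, Canad. Math. Bull. 50 (2007), 161--171.

\bibitem[B]{B} V.~Batyrev, \emph{Dual polyhedra and mirror symmetry for Calabi--Yau hypersurfaces in toric varieties}, J. Algebraic Geom. 3 (1994), 493--535.

\bibitem[BH]{BH} F.~Beukers, G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989), 325--354.

\bibitem[BLP]{BLP} G.~Bini, R.~Laterveer, G.~Pacienza, \emph{Voisin's conjecture for zero-cycles on Calabi--Yau varieties and their mirrors}, arXiv:1706.00472.

\bibitem[Ch]{Ch} A.~Chatzistamatiou, \emph{First coniveau notch of the Dwork family and its mirror}, arXiv:0804.2472.

\bibitem[CG]{CG} N.~Chriss, V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[F]{F} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

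\bibitem[FH]{FH} W.~Fulton, J.~Harris, \emph{Representation theory}, Springer, 1991.

\bibitem[HNY]{HNY} J.~Heinloth, B.~C.~Ng\^o, Z.~Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. 177 (2013), 241--310.

\bibitem[ILP]{ILP} R.~Inoue, T.~Lam, P.~Pylyavskyy, \emph{Toric networks, geometric $R$-matrices and generalized discrete Toda lattices}, arXiv:1504.03448.

\bibitem[KY]{KY} M.~Kamgarpour, L.~Yi, \emph{Geometric Langlands for hypergeometric sheaves}, arXiv:2006.10870.

\bibitem[Ka]{Ka} N.~Katz, \emph{Another look at the Dwork family}, in: Algebra, arithmetic, and geometry, Vol.~II, Progr. Math. 270, Birkh\"auser, 2009.

\bibitem[Ki]{Ki} S.-I.~Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. 331 (2005), 173--201.

\bibitem[L]{L} R.~Laterveer, \emph{Some desultory remarks concerning algebraic cycles and Calabi--Yau threefolds}, arXiv:1602.04945.

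\bibitem[OY]{OY} N.~Otsubo, T.~Yamazaki, \emph{Motivic Gauss and Jacobi sums}, arXiv:2402.06072.

\bibitem[P]{P} C.~Pedrini, \emph{On the finite dimensionality of a K3 surface}, Manuscripta Math. 138 (2012), 59--72.

\bibitem[T]{T} B.~Totaro, \emph{The motive of a classifying space}, Geom. Topol. 20 (2016), 2079--2133.

\bibitem[V1]{V1} C.~Voisin, \emph{Remarks on zero-cycles of self-products of varieties}, in: Moduli of vector bundles, Lecture Notes in Pure and Appl. Math. 179, Dekker, 1996, 265--285.

\bibitem[V2]{V2} C.~Voisin, \emph{The generalized Hodge and Bloch conjectures are equivalent for general complete intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 449--475.

\bibitem[V3]{V3} C.~Voisin, \emph{Chow rings, decomposition of the diagonal, and the topology of families}, Ann. of Math. Studies 187, Princeton, 2014.

\bibitem[W]{W} D.~Wan, \emph{Mirror symmetry for zeta functions}, in: Mirror symmetry V, AMS/IP Stud. Adv. Math. 38, 2006, 159--184.

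\end{thebibliography}

\end{document}
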